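\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\EEE}{\mathcal{E}}
\newcommand{\III}{\mathcal{I}}
\newcommand{\KKK}{\mathcal{K}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\NNN}{\mathcal{N}}
\newcommand{\RRR}{\mathcal{R}}
\newcommand{\WWW}{\mathcal{W}}
\newcommand{\hdot}{\dot{H}^1}
\newcommand{\NH}[1]{\|#1\|_{\hdot}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Id}{Id}

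\numberwithin{equation}{section}

\title[Nonradial energy-critical NLS in dimension three]{Scattering below the ground state for nonradial energy-critical NLS in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the focusing quintic Schr\"odinger equation in $\RR^3$, with ground state $W$. Kenig and Merle proved that radial solutions whose energy and gradient are smaller than those of $W$ are global and scatter. The symmetry assumption has since been removed in all dimensions larger than three. We remove it in dimension three. The main point is that, in this dimension and up to the energy of $W$, the virial functional has a sign in each direction separately.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The subject of this article is the focusing energy-critical Schr\"odinger equation in three space dimensions,
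\begin{equation}
\label{CP}
\left\{
\begin{gathered}
i\partial_t u+\Delta u+|u|^4u=0,\quad (t,x)\in I\times\RR^3\\
u_{\restriction t=0}=u_0\in\hdot,
\end{gathered}\right.
\end{equation}
where $\hdot=\hdot(\RR^3,\CC)$ is normed by $\NH{f}=\|\nabla f\|_{L^2}$. By \cite{CaWe90}, each $u_0$ gives rise to a solution on a maximal interval $(T_-,T_+)$. It belongs to $S(J):=L^{10}(J\times\RR^3)$ for every compact subinterval $J$, and it conserves the energy
$$E(u)=\frac12\int|\nabla u|^2-\frac16\int|u|^6.$$
When $\|u\|_{S(0,T_+)}$ is finite, $T_+=+\infty$ and $u$ scatters: $e^{-it\Delta}u(t)$ has a limit in $\hdot$ as $t\to+\infty$. The equation is preserved by phase rotations, by $u(t)\mapsto\overline{u}(-t)$, and by $u(t)\mapsto u(t_0+\lambda^2t)_{[\lambda,x_0]}$, where
$$f_{[\lambda,x_0]}(x):=\lambda^{1/2}f(x_0+\lambda x),\quad \lambda>0,\ x_0\in\RR^3.$$

The function $W=(1+|x|^2/3)^{-1/2}$ is a stationary solution, with $\int|\nabla W|^2=\int W^6=3E(W)$. According to Aubin and Talenti \cite{Au76,Ta76},
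\begin{equation}
\label{Sobolev}
\forall f\in\hdot,\quad \int|f|^6\leq\frac{1}{9E(W)^2}\left(\int|\nabla f|^2\right)^3,
\end{equation}
and the only extremizers are the complex multiples of the functions $W_{[\lambda,x_0]}$.

Kenig and Merle \cite{KeMe06} showed, in dimensions $3$, $4$ and $5$, that a \emph{radial} solution such that
\begin{equation}
\label{below}
E(u_0)<E(W),\quad \NH{u_0}<\NH{W}
\end{equation}
is global and scatters. The conjecture that symmetry is not needed was proved by Killip and Visan \cite{KiVi10} in dimensions $5$ and higher, and by Dodson \cite{Do19} in dimension $4$. For the defocusing equation in dimension $3$, the corresponding step from the radial case \cite{Bo99} to the general case is the work of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT08}. To our knowledge the focusing problem in dimension $3$ has remained open. See \cite{ChHa26} for a recent reduction, with a rigidity result under a finite mass assumption. Our main result settles this case.

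\begin{theo}
\label{th.scatter}
Let $u_0\in\hdot(\RR^3)$ satisfy \eqref{below}. Then the solution $u$ of \eqref{CP} is defined on $\RR$ and $\|u\|_{S(\RR)}<\infty$. In particular, $u$ scatters in both time directions.
\end{theo}

By the concentration-compactness argument of \cite{KeMe06}, Theorem \ref{th.scatter} follows from the next statement, which also covers the threshold energy.

\begin{theo}
\label{th.rigid}
Let $u$ be a nonzero solution of \eqref{CP} with $E(u_0)\leq E(W)$ and $\NH{u_0}\leq\NH{W}$. Assume that, for some functions $\lambda(t)>0$ and $x(t)\in\RR^3$, the set
\begin{equation}
\label{compact}
\big\{u(t)_{[\lambda(t),x(t)]},\ t\in[0,T_+)\big\}
\end{equation}
has compact closure in $\hdot$. Then $E(u_0)=E(W)$, and there exist $\theta\in\RR$ and sequences $t_n\to T_+$, $\lambda_n>0$, $x_n\in\RR^3$ such that $u(t_n)_{[\lambda_n,x_n]}\to e^{i\theta}W$ in $\hdot$.
\end{theo}

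\begin{remark}
In \cite{KiVi10}, scattering is obtained under the weaker assumption $\sup_t\NH{u(t)}<\NH{W}$. We do not prove this in dimension $3$: the bound on the energy is used in an essential way in Lemma \ref{lem.sign}.
\end{remark}

\begin{remark}
Radial solutions of energy $E(W)$ were classified by Duyckaerts and Merle \cite{DuMe09}, who take the theory below the threshold as an input. Theorem \ref{th.rigid} is a nonradial counterpart of the first step of their rigidity argument. We do not carry out the rest of the classification here.
\end{remark}

Our proof has a point in common with the virial argument of \cite[Section 3]{DuMe09}. There, the constraint on the energy turns the derivative of the localized virial into a multiple of the defect $\NH{W}^2-\NH{u}^2$, plus a remainder. The variational characterization of $W$ gives the sign and the zeros of this defect, and integration along a compact trajectory forces it to vanish along a sequence of times.

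We consider the virial in each direction separately. If $\nu$ is a unit vector and $\nabla_{\nu^\perp}$ is the gradient in the orthogonal plane, then
\begin{equation}
\label{direction}
\int|\partial_\nu f|^2-\frac13\int|f|^6=2E(f)-\int|\nabla_{\nu^\perp}f|^2.
\end{equation}
The left-hand side is the virial functional in the direction $\nu$. When $E(f)=E(W)$, the right-hand side is the transverse defect $\int|\nabla_{\nu^\perp}W|^2-\int|\nabla_{\nu^\perp}f|^2$. Identity \eqref{direction} is specific to the quintic power, which is mass-critical on the line; one-directional virial identities were used to prove blow-up by Martel \cite{Ma97}. We show that \eqref{direction} is nonnegative, for every $\nu$, under the size assumptions of Theorem \ref{th.rigid}.

This matters for the following reason. In dimension $3$ a compact solution cannot be expected to decay faster than $W$, so that its mass in a ball of radius $R$ may be of order $R$. This growth calls for the interaction Morawetz weight $|x-y|$ of \cite{CKSTT04} rather than a quadratic weight. The Hessian of $|x-y|$ is far from isotropic, and the usual virial functional, which is the sum of \eqref{direction} over an orthonormal basis, does not control the resulting terms. The sign of \eqref{direction} does.

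Several other tools come from earlier works. The Duhamel formula without linear term is from \cite{TaViZh08}, and its use to gain decay is from \cite{KiVi10}. The control of the local mass by pairing the forward and backward formulas goes back to \cite{CKSTT08} and \cite{KiVi12}. Interaction virial estimates for focusing equations, with a radius that follows a smoothed version of the scale of the solution, are due to Dodson \cite{Do15,Do19}. Here the smoothing is made possible by Lemma \ref{lem.mass}, which shows that the scale cannot be square integrable in time.

The paper is organized in the following way. Section \ref{sec.compact} associates to $u$ a family of global solutions which is compact up to the symmetries. Section \ref{sec.decay} gives spatial decay for those of bounded scale, and a partition of the time axis adapted to the scale. Section \ref{sec.virial} contains the sign property and the virial estimate. The two theorems are deduced in Section \ref{sec.proof}, and some elementary inequalities are proved in the appendix.

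\section{Compactness properties at and below the threshold}
\label{sec.compact}

We write $F(u)=|u|^4u$ and
$$\RRR:=\big\{f\in\hdot,\ E(f)\leq E(W),\ \NH{f}\leq\NH{W}\big\},\qquad \WWW:=\big\{e^{i\theta}W_{[\lambda,x_0]}\big\}.$$
The \emph{scale} $\ell(f)$ of $f\in\hdot\setminus\{0\}$ is the unique $\ell>0$ such that $\NH{e^{\ell^2\Delta}f}=\frac12\NH{f}$. It depends continuously on $f$, and $\ell(f_{[\lambda,x_0]})=\ell(f)/\lambda$, $\ell(\overline f)=\ell(f)$. The goal of this section is the following proposition, whose proof uses standard arguments (compare \cite{KeMe06,KiVi10}).

\begin{prop}
\label{prop.K}
Let $u$ be as in Theorem \ref{th.rigid}. There is a nonempty compact set $\KKK\subset\RRR\setminus\{0\}$, stable by complex conjugation, such that, with
$$\AAA:=\big\{f_{[\lambda,x_0]},\ f\in\KKK,\ \lambda>0,\ x_0\in\RR^3\big\},$$
the following properties hold.
\begin{enumerate}
\item \label{K.limit} If $f\in\KKK$, then $\ell(f)=1$, and $f$ or $\overline f$ is the limit of a sequence $u(t_n)_{[\lambda_n,x_n]}$ with $t_n\to T_+$.
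\item \label{K.global} A solution $v$ with $v(0)\in\AAA$ is defined on $\RR$, takes its values in $\AAA$, and $e^{-it\Delta}v(t)\rightharpoonup0$ in $\hdot$ as $t\to\pm\infty$.
\item \label{K.scale} For every $\tau>0$ there is $C_\tau$ such that, for all these solutions,
\begin{equation}
\label{slow}
|t'-t|\leq\tau\,\ell(v(t))^2\Longrightarrow C_\tau^{-1}\leq\frac{\ell(v(t'))}{\ell(v(t))}\leq C_\tau.
\end{equation}
\item \label{K.bounded} One of these solutions satisfies $\ell(v(t))\leq1$ for all $t\in\RR$.
\end{enumerate}
\end{prop}

\subsection{Preliminaries on the Cauchy problem}
We will use two known results. Neither of them assumes symmetry.

\begin{lemma}
\label{lem.CP}
\begin{enumerate}
\item[]
\item \label{CP.cont} \emph{Continuity of the flow} (\cite[Section 2]{KeMe06}). Let $v$ be a solution on a compact interval $J\ni0$, and let $v_n(0)\to v(0)$ in $\hdot$. For large $n$, the solutions $v_n$ are defined on $J$, are bounded in $S(J)$, and converge to $v$ in $C^0(J,\hdot)$.
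\item \label{CP.crit} \emph{Critical element} (\cite[Propositions 4.1 and 4.2]{KeMe06}). If Theorem \ref{th.scatter} is false, there is a solution satisfying \eqref{below} and $\|u\|_{S(0,T_+)}=\infty$, for which a set of the form \eqref{compact} has compact closure.
\end{enumerate}
\end{lemma}

\begin{claim}
\label{claim.R}
If $f\in\RRR$, then $\int|f|^6\leq\NH{f}^2\leq3E(f)$. If moreover $\NH{f}=\NH{W}$, then $f\in\WWW$. The set $\RRR$ is invariant by the flow.
\end{claim}
\begin{proof}
The first inequality follows from \eqref{Sobolev} and implies the second. If $\NH f=\NH W$, then $E(f)\leq E(W)$ gives $\int|f|^6\geq\int W^6$, so that $f$ is an extremizer and $f\in\WWW$. A solution leaving $\RRR$ would therefore meet $\WWW$, which consists of stationary solutions.
\end{proof}

\subsection{An invariant family of global solutions}
Let us prove Proposition \ref{prop.K}.

\step{Step 1: construction and invariance.}
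The closure of \eqref{compact} is contained in $\RRR$, and its elements have energy $E(u_0)>0$. Thus $\|u(t)\|_{L^6}$ is bounded from below, $u$ does not scatter, and $\|u\|_{S(0,T_+)}=\infty$. Since $f\mapsto f_{[\ell(f),0]}$ is continuous outside $0$, we may assume $\lambda(t)=\ell(u(t))$. Let $\KKK_0$ be the set of limit points of $u(t)_{[\lambda(t),x(t)]}$ as $t\to T_+$, and let $\KKK$ be the union of $\KKK_0$ and of its complex conjugate. Then \eqref{K.limit} holds.

Let $v(0)=\lim u(t_n)_{[\lambda(t_n),x(t_n)]}\in\KKK_0$, let $s$ be in the maximal interval of $v$, and put $t_n'=t_n+\lambda(t_n)^2s$. By Lemma \ref{lem.CP} \eqref{CP.cont}, $u(t'_n)_{[\lambda(t_n),x(t_n)]}\to v(s)$, and the $S$-norm of $u$ between $t_n$ and $t_n'$ is bounded. Hence $t_n'\to T_+$. After extraction, $u(t_n')_{[\lambda(t_n'),x(t_n')]}$ tends to some $g\in\KKK_0$. The dilations and translations which relate these two sequences stay in a compact set, since otherwise the first one would tend weakly to $0\neq v(s)$. Thus $v(s)\in\AAA$. By the symmetries of the equation, $\AAA$ is invariant.

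\step{Step 2: weak limit and global existence.}
Let $v$ be a solution with values in $\AAA$, and $T_*$ its maximal forward time. By compactness, the solutions with data in $\KKK$ have a common interval of existence. By scaling, if $T_*<\infty$ then $\ell(v(t))^2\leq C(T_*-t)$.

We claim that $e^{-it\Delta}v(t)\rightharpoonup0$ as $t\to T_*$. By density and the compactness of $\KKK$, it suffices to show that
$$\Big(\ell^{-1/2}g\big((\cdot-x_0)/\ell\big),\,e^{it\Delta}\varphi\Big)_{\hdot},\qquad \ell=\ell(v(t)),$$
tends to $0$ uniformly in $x_0$, for fixed $\hat g,\hat\varphi\in C_0^\infty(\RR^3\setminus\{0\})$. This scalar product vanishes unless $\ell$ lies in a fixed compact subset of $(0,\infty)$, which settles the case $T_*<\infty$. For such $\ell$ it is $O(t^{-3/2})$ by the dispersive inequality, which settles the other case. Duhamel's formula now gives
\begin{equation}
\label{Duhamel}
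v(t)=-i\lim_{T\to T_*}\int_t^Te^{i(t-s)\Delta}F(v(s))\,ds\quad\text{weakly in }\hdot.
\end{equation}
As $F(v)$ is bounded in $L^{6/5}\subset\dot H^{-1}$, a finite $T_*$ would give $\|v(t)\|_{\dot H^{-1}}\leq C(T_*-t)$, and then $\|v(t)\|^2_{L^2}\leq C(T_*-t)$ by interpolation. By conservation of mass $v$ would vanish. Hence $T_*=+\infty$. Negative times are treated by conjugation, and \eqref{K.global} is proved.

\step{Step 3: properties of the scale.}
The function $(t,v(0))\mapsto\ell(v(t))$ is continuous and positive on $[-\tau,\tau]\times\KKK$. This gives \eqref{K.scale} by scaling.

Fix a solution $v$ with values in $\AAA$, and write $\ell(t)=\ell(v(t))$. For every $\tau$ there is a time $t$ such that $\ell(t')\leq2\ell(t)$ whenever $|t'-t|\leq\tau\ell(t)^2$. Indeed, otherwise there would be a sequence with $\ell(t_{k+1})>2\ell(t_k)$ and $|t_{k+1}-t_k|\leq\tau\ell(t_k)^2$. Then $|t_n-t_0|\leq\tau\ell(t_n)^2$, and \eqref{slow} would give $2^n\leq C_\tau$ for all $n$.

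Take such times for a sequence $\tau\to\infty$, and translate and rescale so that the data at these times belong to $\KKK$. A subsequence converges, locally uniformly in time, to a solution with values in $\AAA$ whose scale is at most $2$ on $\RR$. A dilation yields \eqref{K.bounded}.\qed

\medskip

From now on $\KKK$ is fixed, and all constants may depend on it. An \emph{$\AAA$-solution} is a solution with values in $\AAA$. We denote it again by $u$, write $\ell(t)=\ell(u(t))$, and choose $x(t)$ such that
\begin{equation}
\label{center}
u(t)_{[\ell(t),x(t)]}\in\KKK.
\end{equation}
The set of admissible couples $(t,x)$ is closed, with nonempty compact sections, so that $x(t)$ can be taken measurable.

\section{Decay of solutions with bounded scale}
\label{sec.decay}

Fix a smooth nonincreasing function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\kappa>0$, let $P_{\leq\kappa}$ be the Fourier multiplier $\chi(|\xi|/\kappa)$, and $P_\kappa=P_{\leq\kappa}-P_{\leq\kappa/2}$. We denote by $\MMM$ the Hardy--Littlewood maximal operator. For a function $f$ on $\RR^3$ and a function $g$ on $\RR$, let
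$$\beta(f):=\sup_{\kappa>0}\frac1\kappa\|P_{\leq\kappa}f\|_{L^\infty},\qquad \|g\|_{(T)}^2:=\sup_{T'\geq T}\frac1{T'}\int_{-T'}^{T'}g^2.$$
The following classical inequalities are proved in Appendix \ref{app.classical}, with $C$ independent of $T>0$:
\begin{gather}
\label{refined}
\|f\|_{L^4}^2\leq C\beta(f)\NH f,\qquad \|f\|_{L^5}^5\leq C\beta(f)\NH f^4,\\
\label{maximal}
\|\MMM g\|_{(T)}\leq C\|g\|_{(T)}.
\end{gather}

\begin{prop}
\label{prop.decay}
Let $I=[0,+\infty)$ or $I=\RR$, and let $u$ be an $\AAA$-solution with $\ell\leq1$ on $I$. Put $q(t):=\one_I(t)\int|u(t)|^5$. Then $q$ and $\|u(t)\|_{L^4}$ are bounded on $I$, and
\begin{gather}
\label{beta.q}
\forall t\in I,\quad \beta(u(t))\leq C\MMM q(t),\\
\label{q.mean}
\forall T>0,\quad \|q\|_{(T)}+\|\MMM q\|_{(T)}\leq C\|\one_I\ell^{1/2}\|_{(T)}.
\end{gather}
If $I=\RR$, then for all $t\in\RR$, $x_0\in\RR^3$ and $R>0$,
\begin{equation}
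\label{local.mass}
\int_{|x-x_0|\leq R}|u(t,x)|^2dx\leq CR\,\big(\MMM q(t)\big)^2.
\end{equation}
\end{prop}

We will deduce from it that the scale cannot have short peaks.

\begin{prop}
\label{prop.blocks}
Let $u$ be an $\AAA$-solution with $\ell\leq1$ on $\RR$. Then $\int_\RR\ell^2=\infty$. Moreover, for every $\Lambda>0$ there exist a constant $C_\Lambda'$ and an increasing sequence $(t_k)_{k\in\ZZ}$, with $t_k\to\pm\infty$ as $k\to\pm\infty$, such that, if $I_k:=[t_k,t_{k+1}]$ and $h_k:=\max_{I_k}\ell$,
\begin{equation}
\label{blocks}
h_k\leq C'_\Lambda\min_{I_k}\ell,\qquad \int_{I_k}\ell(t)^2dt\geq\Lambda h_k^4.
\end{equation}
\end{prop}

\subsection{Spatial decay}
We prove Proposition \ref{prop.decay}. By the Bernstein and dispersive inequalities,
\begin{equation}
\label{dispersive}
\|e^{is\Delta}P_{\leq\kappa}f\|_{L^\infty}\leq C\min(\kappa^3,|s|^{-3/2})\|f\|_{L^1},\qquad \int_0^\infty\min(\kappa^3,s^{-3/2})\,ds=3\kappa.
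\end{equation}
Let $\eta>0$. By compactness, there is $\kappa_*=\kappa_*(\eta)$ such that
\begin{equation}
\label{low.small}
\kappa\leq\kappa_*/\ell(t)\Longrightarrow\NH{P_{\leq\kappa}u(t)}\leq\eta.
\end{equation}
Below, only the constants denoted by $C_\eta$ depend on $\eta$.

\step{Step 1: a uniform bound.}
Let
$$b(\kappa):=\frac1\kappa\sup_{t\in I}\|P_{\leq\kappa}u(t)\|_{L^\infty},\qquad \tilde b(\kappa):=\sup_{\kappa'\geq\kappa/2}b(\kappa').$$
By Bernstein's inequality, $b(\kappa)\leq C\kappa^{-1/2}$. We first show
\begin{equation}
\label{PF}
\forall t\in I,\ \forall\kappa>0,\quad \|P_\kappa F(u(t))\|_{L^1}\leq C_\eta+C\eta^4\tilde b(\kappa).
\end{equation}
We use twice the inequality
\begin{equation}
\label{diffF}
\|F(f+g)-F(f)\|_{L^1}\leq C\|g\|_{L^5}^5+C\|g\|_{L^2}\|f\|_{L^8}^4.
\end{equation}
Let $w=P_{\leq\kappa_*}u(t)$, so that $\NH w\leq\eta$. Since $\|u-w\|_{H^1}+\|w\|_{L^8}\leq C_\eta$, we have $\|F(u)-F(w)\|_{L^1}\leq C_\eta$. Next, write $w=w_1+w_2$ with $w_1=P_{\leq\kappa}w$. As $P_{\leq\kappa'}w_2=0$ for $\kappa'\leq\kappa/2$, we have $\beta(w_2)\leq C\tilde b(\kappa)$. Using \eqref{refined}, we get
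$$\|w_2\|_{L^5}^5\leq C\eta^4\tilde b(\kappa),\quad \|w_2\|_{L^2}\leq \frac{C\eta}{\kappa},\quad \|w_1\|_{L^8}^4\leq\|w_1\|_{L^\infty}\|w_1\|_{L^6}^3\leq C\eta^3\kappa\,\tilde b(\kappa).$$
Thus $\|F(w)-F(w_1)\|_{L^1}\leq C\eta^4\tilde b(\kappa)$ by \eqref{diffF}. Finally,
$$\|P_\kappa F(w_1)\|_{L^1}\leq\frac C\kappa\|\nabla F(w_1)\|_{L^1}\leq\frac C\kappa\NH{w_1}\|w_1\|_{L^8}^4\leq C\eta^4\tilde b(\kappa),$$
and \eqref{PF} follows.

By \eqref{Duhamel} and \eqref{dispersive}, $\|P_\kappa u(t)\|_{L^\infty}\leq C\kappa\sup_{s\in I}\|P_\kappa F(u(s))\|_{L^1}$ for $t\in I$. Summing over the frequencies $2^{-j}\kappa$, we obtain
$$b(\kappa)\leq C_\eta+C\eta^4\sum_{j\geq0}2^{-j}\tilde b(2^{-j}\kappa).$$
For $\kappa_0>0$, put $\gamma(\kappa)=\max\big(1,(\kappa_0/\kappa)^{1/2}\big)$ and $Z=\sup_\kappa b(\kappa)/\gamma(\kappa)$, which is finite. Then $\tilde b(2^{-j}\kappa)\leq2^{(j+1)/2}Z\gamma(\kappa)$, so that $Z\leq C_\eta+C\eta^4Z$. If $\eta$ is small, this bounds $Z$ independently of $\kappa_0$. Letting $\kappa_0\to0$, we see that $\beta(u(t))$ is bounded on $I$. By \eqref{refined}, so are $\|u(t)\|_{L^4}$ and $q$.

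\step{Step 2: estimates in the mean.}
Since $\|F(u(t))\|_{L^1}=q(t)$, \eqref{Duhamel} and \eqref{dispersive} give, for $t\in I$,
$$\|P_{\leq\kappa}u(t)\|_{L^\infty}\leq C\int_0^\infty\min(\kappa^3,s^{-3/2})\,q(t+s)\,ds\leq C\kappa\MMM q(t).$$
This is \eqref{beta.q}. Now let $w=P_{\leq\kappa_*/\ell(t)}u(t)$. Then
$$\|u-w\|_{L^5}^5\leq\|u-w\|_{L^2}^{1/2}\|u-w\|_{L^6}^{9/2}\leq C_\eta\ell(t)^{1/2},$$
while $\|w\|_{L^5}^5\leq C\eta^4\beta(u(t))$ by \eqref{refined} and \eqref{low.small}. Hence
$$q\leq C_\eta\one_I\ell^{1/2}+C\eta^4\MMM q.$$
The norm $\|q\|_{(T)}$ is finite by Step 1. For small $\eta$, \eqref{maximal} yields \eqref{q.mean}.

\step{Step 3: the local mass.}
Assume $I=\RR$ and, translating, $x_0=0$. Write $F(s)=F(u(s))$. By Proposition \ref{prop.K} \eqref{K.global}, both functions
$$u_\eps^+=-i\int_\eps^{1/\eps}e^{-is\Delta}F(t+s)\,ds,\qquad u_\eps^-=i\int_\eps^{1/\eps}e^{i\sigma\Delta}F(t-\sigma)\,d\sigma$$
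converge weakly to $u(t)$ in $\hdot$ as $\eps\to0$. It is therefore enough to bound $\int e^{-|x|^2/R^2}u^+_\eps\overline{u^-_{\eps'}}\,dx$ uniformly in $\eps$ and $\eps'$.

Insert the kernel of the Schr\"odinger group. All the integrals converge absolutely. Up to a factor of modulus one, the integral in $x$ has the form
$$\int e^{-\zeta|x|^2+i\xi\cdot x}dx,\qquad \xi\in\RR^3,\quad \zeta=\frac1{R^2}+\frac i{4s}+\frac i{4\sigma},$$
and its modulus is at most $(\pi/|\zeta|)^{3/2}$. The two kernels contribute a factor $C(s\sigma)^{-3/2}$, so that
$$\int e^{-|x|^2/R^2}|u(t)|^2dx\leq C\int_0^\infty\!\!\int_0^\infty\frac{q(t+s)\,q(t-\sigma)}{(s+\sigma+s\sigma/R^2)^{3/2}}\,ds\,d\sigma.$$
Since $(s+\sigma+s\sigma/R^2)^2\geq s\sigma(1+s/R^2)(1+\sigma/R^2)$, the kernel is at most $k(s)k(\sigma)$, where $k(s)=s^{-3/4}(1+s/R^2)^{-3/4}$. The function $k$ is decreasing, with integral $CR^{1/2}$. This gives \eqref{local.mass}.\qed

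\subsection{Absence of short peaks of the scale}
The next lemma is a consequence of the conservation of mass. The mass of $u$ may be infinite, so we apply it to the difference between $u$ and a free solution.

\begin{lemma}
\label{lem.mass}
If $u$ is an $\AAA$-solution with $\ell\leq1$ on $[0,+\infty)$, then $\int_0^\infty\ell^2=\infty$.
\end{lemma}
\begin{proof}
Assume that the integral is finite. Then $\int_0^T\ell=o(T^{1/2})$ as $T\to\infty$, and by \eqref{q.mean}
\begin{equation}
\label{q.small}
\int_0^Tq^2=o(T^{1/2}),\qquad \int_0^Tq=o(T^{3/4}).
\end{equation}
Fix $T>0$, and let $w(t)=e^{i(t-T)\Delta}u(T)$ and $v=u-w$. By \eqref{Duhamel}, for $0\leq t<T$,
$$\|w(t)\|_{L^\infty}\leq C\int_T^\infty\frac{q(s)}{(s-t)^{3/2}}\,ds.$$
We have $i\partial_tv+\Delta v+F(u)=0$ and $v(T)=0$. Thus $v$ is continuous with values in $\hdot\cap\dot H^{-1}\subset H^1$, and $\partial_tv$ is continuous with values in $H^{-1}$. Since $F(u)\overline u$ is real,
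$$\frac{d}{dt}\|v\|_{L^2}^2=-2\im\int F(u)\overline v=2\im\int F(u)\overline w.$$
Consequently
$$\|u(0)-e^{-iT\Delta}u(T)\|_{L^2}^2\leq CD(T),\qquad D(T):=\int_0^T\!\!\int_T^\infty\frac{q(t)q(s)}{(s-t)^{3/2}}\,ds\,dt.$$
Averaging in $T$, we get
$$\frac1{T_0}\int_{T_0}^{2T_0}D(T)\,dT\leq\frac1{T_0}\iint_{0<t<s<4T_0}\frac{q(t)q(s)}{(s-t)^{1/2}}\,ds\,dt+C\int_0^{2T_0}q(t)\,dt\int_{4T_0}^\infty\frac{q(s)}{s^{3/2}}\,ds.$$
By Young's inequality, the first term is at most $CT_0^{-1/2}\int_0^{4T_0}q^2$. By \eqref{q.small}, it tends to $0$ as $T_0\to\infty$, and the second term is $o(T_0^{3/4})\,o(T_0^{-3/4})$. Hence $D(T_n)\to0$ for a sequence $T_n\to\infty$. As $e^{-iT_n\Delta}u(T_n)\rightharpoonup0$, we obtain $u(0)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.blocks}]
The first assertion follows from Lemma \ref{lem.mass}. Let $\Lambda>0$. There is $\tau>0$ such that every $\AAA$-solution with $\ell(0)=1$ and $\ell\leq1$ on $[0,\tau]$ satisfies
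\begin{equation}
\label{window}
\int_0^\tau\ell^2\geq\Lambda.
\end{equation}
Otherwise, take counterexamples for a sequence $\tau\to\infty$, translated so that their data are in $\KKK$. By Lemma \ref{lem.CP} \eqref{CP.cont}, a subsequence converges to an $\AAA$-solution with $\ell\leq1$ on $[0,+\infty)$ and $\int_0^\infty\ell^2\leq\Lambda$. This contradicts Lemma \ref{lem.mass}. By conjugation, the same property holds on $[-\tau,0]$.

Let $t_0=0$. Given $t_k$, $k\geq0$, the intermediate value theorem and the bound $\ell\leq1$ provide $t_{k+1}>t_k$ such that
$$t_{k+1}-t_k=2\tau\max_{[t_k,t_{k+1}]}\ell^2=2\tau h_k^2.$$
Proceed symmetrically for negative $k$. Since $\ell$ is bounded from below on compact sets, $t_k\to\pm\infty$.

Let $t_*\in I_k$ with $\ell(t_*)=h_k$. The first inequality in \eqref{blocks} follows from \eqref{slow} at $t_*$, with $C'_\Lambda=C_{2\tau}$. Furthermore, $I_k$ contains $[t_*,t_*+\tau h_k^2]$ or $[t_*-\tau h_k^2,t_*]$. The second inequality is then \eqref{window}, rescaled.
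\end{proof}

\section{The virial estimate}
\label{sec.virial}

In this section we bound from below the derivative of an interaction virial quantity, assuming that $\KKK$ does not meet $\WWW$ (Proposition \ref{prop.virial}). For symmetric matrices, we write $H:H'=\tr(HH')$.

\subsection{Sign of the virial in each direction}
Let $(\nu_1,\nu_2,\nu_3)$ be an orthonormal basis. Apply \eqref{Sobolev} after dilating the three coordinates by factors whose product is $1$, and optimize over these factors. This gives
\begin{equation}
\label{aniso}
\int|f|^6\leq\frac{3}{E(W)^2}\,a_1a_2a_3,\qquad a_j:=\int|\partial_{\nu_j}f|^2.
\end{equation}
For a real-valued $\rho\in\hdot$, consider the symmetric matrix
$$\Sigma(\rho):=\int\Big(\nabla\rho\otimes\nabla\rho-\frac13\rho^6\Id\Big)dx.$$
It is unchanged when $\rho$ is replaced by $\rho_{[\lambda,x_0]}$.

\begin{lemma}
\label{lem.sign}
Let $f\in\RRR\setminus\{0\}$. The matrix $\Sigma(|f|)$ is nonnegative. If $f\notin\WWW$, its rank is at least $2$.
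\end{lemma}
\begin{proof}
The function $\rho=|f|$ belongs to $\RRR$, since $|\nabla\rho|\leq|\nabla f|$. Take any orthonormal basis, and let $a_j=\int|\partial_{\nu_j}\rho|^2$ and $b=a_2+a_3$. The $a_j$ are positive by \eqref{aniso}. By \eqref{direction} and \eqref{aniso},
\begin{equation}
\label{sign.key}
2E(\rho)-b=\Sigma(\rho)\nu_1\cdot\nu_1\geq a_1\Big(1-\frac{a_2a_3}{E(W)^2}\Big)\geq a_1\Big(1-\frac{b^2}{4E(W)^2}\Big).
\end{equation}
These inequalities hold for any real function in $\hdot$.

Assume $b>2E(W)$, and choose $s\in(0,1)$ with $s^2b=2E(W)$. Applied to $s\rho$, \eqref{sign.key} gives $E(s\rho)\geq E(W)$. But $\int\rho^6\leq\int|\nabla\rho|^2$ by Claim \ref{claim.R}, so that $s\mapsto E(s\rho)$ is strictly increasing on $[0,1]$. Thus $E(\rho)>E(W)$, which is false. Hence $b\leq2E(W)$, and $\Sigma(\rho)\geq0$ by \eqref{sign.key}.

If $\nu_1$ is in the kernel of $\Sigma(\rho)$, then $a_2a_3\geq E(W)^2$ by \eqref{sign.key}. Together with $a_2+a_3\leq2E(W)$, this forces $a_2=a_3=E(W)$. If $\nu_2$ is also in the kernel, then $a_1=E(W)$ as well. In this case $\NH f\geq\NH\rho=\NH W$, and $f\in\WWW$ by Claim \ref{claim.R}.
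\end{proof}

The map $f\mapsto|f|$ is continuous on $\hdot$. Therefore, if $\KKK\cap\WWW=\emptyset$, there is $c_0>0$ such that for all $f\in\AAA$ and all unit vectors $\nu$,
\begin{equation}
\label{coercive}
(\nu\otimes\nu):\Sigma(|f|)\geq0,\qquad (\Id-\nu\otimes\nu):\Sigma(|f|)\geq c_0.
\end{equation}

\subsection{The weight and the virial identity}
For $L>0$ and $m\geq0$, let
$$\MMM_Lm(y):=\sup_{r\geq L}\frac1{r^3}\int_{|x-y|\leq r}m(x)\,dx.$$
We need a regularization of $z/|z|$ which is exactly $z/|z|$ outside a ball. Write $\hat z=z/|z|$.

\begin{lemma}
\label{lem.weight}
There exist $A\geq4$ and a smooth vector field $X(z)=\phi(|z|)\hat z$, with $\phi'\geq0$, $r(1+r^2)^{-1/2}\leq\phi(r)\leq1$ and $\phi=1$ on $[2A,\infty)$, such that the fields $X_L:=X(\cdot/L)$ satisfy
\begin{equation}
\label{X.bounds}
|\nabla X_L(z)|\leq\frac{C}{L+|z|},\qquad |\nabla^2X_L(z)|\leq\frac{C}{(L+|z|)^2},
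\end{equation}
and the two following inequalities. For all nonnegative $m\in L^2$,
\begin{equation}
\label{bilaplacian}
-\iint(\Delta\dv X_L)(x-y)\,m(x)m(y)\,dx\,dy\geq c\int m\,\MMM_Lm.
\end{equation}
For all real-valued $g\in\hdot$, $y\in\RR^3$ and $R\geq8L$,
\begin{multline}
\label{weighted}
\int_{|x-y|\leq R/2}\frac{g(x)^6}{L+|x-y|}\,dx\\
\leq C\NH g^4\left(\int_{|x-y|\leq R}\nabla X_L(x-y):\nabla g\otimes\nabla g\,dx+\MMM_L(g^2)(y)\right).
\end{multline}
The positive constants $A$, $c$ and $C$ are absolute.
\end{lemma}
The proof is in Appendix \ref{app.weight}. Note that
\begin{equation}
\label{DX}
\nabla X_L(z)=\frac1L\phi'\Big(\frac{|z|}L\Big)\hat z\otimes\hat z+\frac1{|z|}\phi\Big(\frac{|z|}L\Big)(\Id-\hat z\otimes\hat z)
\end{equation}
is even, symmetric and nonnegative.

Let $u$ be an $\AAA$-solution with $\ell\leq1$ on $\RR$. Put $m=|u|^2$ and $p=\im(\overline u\nabla u)$. For $R\geq8AL$, define
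$$Y(z):=\chi(|z|/R)X_L(z),\qquad G_{L,R}(t):=\iint m(t,y)\,Y(x-y)\cdot p(t,x)\,dx\,dy.$$
The functions $m$ and $p$ are bounded in $L^3$ and $L^{3/2}$ respectively, and $X_L-X_{L'}$ is supported in $\{|z|\leq2A\max(L,L')\}$. By Young's inequality,
\begin{equation}
\label{G.bounds}
|G_{L,R}(t)|\leq CR^3,\qquad |G_{L,R}(t)-G_{L',R}(t)|\leq C\big(L^3+L'^3\big).
\end{equation}
The interaction virial identity of \cite{CKSTT04}, justified in Appendix \ref{app.virial}, reads
\begin{multline}
\label{virial}
G_{L,R}'=2\iint\nabla Y(x-y):\Big[m(y)\re(\nabla\overline u\otimes\nabla u)(x)-p(x)\otimes p(y)\Big]\\
-\frac23\iint(\dv Y)(x-y)\,m(y)|u(x)|^6-\frac12\iint(\Delta\dv Y)(x-y)\,m(x)m(y).
\end{multline}

\subsection{A bound from below for $G'_{L,R}$}
\begin{prop}
\label{prop.virial}
Assume $\KKK\cap\WWW=\emptyset$, and let $u$ be an $\AAA$-solution with $\ell\leq1$ on $\RR$. There exist $c,C>0$, $L_0\geq1$ and a function $\eps(R)$, tending to $0$ as $R\to\infty$, such that for all $t\in\RR$, $L\geq L_0\ell(t)$ and $R\geq8AL$,
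\begin{multline}
\label{lower}
G'_{L,R}(t)\geq c\int_{|y-x(t)|\leq R/2}\frac{m(t,y)}{L+|y-x(t)|}\,dy\\
-\frac CR\int_{R/8\leq|y-x(t)|\leq3R}m(t,y)\,dy-\eps(R)\big(\MMM q(t)\big)^2.
\end{multline}
\end{prop}
\begin{proof}
Fix $t$, and translate so that $x(t)=0$. Let $\rho=|u|$ and
$$\EEE(y):=\frac1R\one_{\{R/8\leq|y|\leq3R\}}+\frac1R\int_{|x-y|\leq2R,\ |x|\geq R/8}\big(|\nabla u|^2+|u|^6\big)dx.$$
Separating the regions $|x|\leq R/8$ and $|x|\geq R/8$, we see that
\begin{equation}
\label{E.bound}
\frac1R\int_{R/4\leq|x-y|\leq2R}\big(|\nabla u|^2+|u|^6\big)dx\leq C\EEE(y).
\end{equation}

\step{Step 1: elimination of the momentum.}
We have $\nabla Y=H_+-H_-$, where
$$H_+(z)=\chi(|z|/R)\nabla X_L(z),\qquad H_-(z)=-\frac1R\chi'(|z|/R)\,\hat z\otimes\hat z$$
are even and nonnegative. Let $\pi=p/\rho$ where $u\neq0$, and $\pi=0$ elsewhere. Almost everywhere, $\re(\nabla\overline u\otimes\nabla u)=\nabla\rho\otimes\nabla\rho+\pi\otimes\pi$. By symmetry in $x$ and $y$,
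$$2\iint H_+:\big[m(y)\,\pi(x)\otimes\pi(x)-p(x)\otimes p(y)\big]=\iint H_+:\big(\rho(y)\pi(x)-\rho(x)\pi(y)\big)^{\otimes2}\geq0,$$
where $H_+$ is evaluated at $x-y$.

Since $2|p(x)||p(y)|\leq m(y)|\nabla u(x)|^2+m(x)|\nabla u(y)|^2$, \eqref{E.bound} shows that the contribution of $H_-$ to the first two terms of \eqref{virial} is bounded by $C\int m\EEE$. Finally, $|\Delta\dv Y-\Delta\dv X_L|\leq CR^{-3}\one_{\{|z|\leq2R\}}$, because $\Delta\dv\hat z=0$ outside the origin. Using \eqref{bilaplacian}, we obtain
\begin{equation}
\label{step1}
G'_{L,R}\geq2\int m\,\III+c\int m\,\MMM_Lm-C\int m\,\EEE-\frac{C}{R^3}\iint_{|x-y|\leq2R}m(x)m(y),
\end{equation}
where
$$\III(y):=\int H_+(x-y):\Big(\nabla\rho\otimes\nabla\rho-\frac13\rho^6\Id\Big)(x)\,dx.$$

\step{Step 2: the core of the solution.}
Let $\eta\in(0,1/2)$, to be chosen. The constants $C$ below do not depend on $\eta$. By \eqref{center}, compactness and Hardy's inequality, there is $r_0=r_0(\eta)\geq1$ such that, with $r_1=r_0\ell(t)$,
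\begin{equation}
\label{tail}
\int_{|x|\geq r_1}\Big(|\nabla u|^2+|u|^6+\frac{|u|^2}{|x|^2}\Big)dx\leq\eta^2.
\end{equation}
We take $L_0\geq2r_0/\eta$, so that $2r_1\leq\eta L$. Write $\III=\III_1+\III_2$, where the integral is restricted to $\{|x|\leq2r_1\}$ in $\III_1$ and to $\{|x|>2r_1\}$ in $\III_2$. Let
$$\omega(y):=\frac{\one_{\{|y|\leq R/2\}}}{L+|y|}.$$

If $|y|\leq R/2$ and $|x|\leq2r_1$, then $H_+(x-y)=\nabla X_L(x-y)$, and this matrix differs from $\nabla X_L(y)$ by at most $C\eta\,\omega(y)$, according to \eqref{X.bounds}. By \eqref{tail}, \eqref{DX} and \eqref{coercive},
$$\III_1(y)\geq\nabla X_L(y):\Sigma(\rho)-C\eta\,\omega(y)\geq(c_0-C\eta)\,\omega(y).$$
If $|y|>R/2$ and $|x|\leq2r_1$, then $|x-y|\geq R/4$, and \eqref{E.bound} applies. Thus, for all $y$,
\begin{equation}
\label{I1}
\III_1(y)\geq(c_0-C\eta)\,\omega(y)-C\EEE(y).
\end{equation}

\step{Step 3: the tail of the solution.}
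Let $g=\big(1-\chi(|x|/r_1)\big)\rho$. Then $0\leq g\leq\rho$, $g=\rho$ for $|x|\geq2r_1$, and $\NH g\leq C\eta$ by \eqref{tail}. Put
$$J(y):=\int_{|x|>2r_1}H_+(x-y):\nabla\rho\otimes\nabla\rho\,dx\geq0.$$
By \eqref{X.bounds} and \eqref{E.bound},
$$\III_2(y)\geq J(y)-C\int_{|x-y|\leq R/2}\frac{g^6}{L+|x-y|}\,dx-C\EEE(y).$$
Since $H_+=\nabla X_L$ on $\{|z|\leq R\}$, we have
$$\int_{|x-y|\leq R}\nabla X_L(x-y):\nabla g\otimes\nabla g\,dx\leq J(y)+C\omega(y)+C\EEE(y).$$
Here the last two terms bound the contribution of $\{|x|\leq2r_1\}$, for $|y|\leq R/2$ and $|y|>R/2$ respectively. Hence, by \eqref{weighted},
\begin{equation}
\label{I2}
\III_2(y)\geq(1-C\eta^4)J(y)-C\eta^4\omega(y)-C\eta^4\MMM_Lm(y)-C\EEE(y).
\end{equation}
We now fix $\eta$ small enough. The integral $\int m\MMM_Lm$ is finite, since $u(t)\in L^4$. Combining \eqref{step1}, \eqref{I1} and \eqref{I2}, we get
\begin{equation}
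\label{step3}
G'_{L,R}\geq c_0\int m\,\omega-C\int m\,\EEE-\frac{C}{R^3}\iint_{|x-y|\leq2R}m(x)m(y).
\end{equation}

\step{Step 4: the terms at scale $R$.}
By \eqref{local.mass},
$$\int m\,\EEE\leq\frac1R\int_{R/8\leq|y|\leq3R}m+C(\MMM q)^2\int_{|x|\geq R/8}\big(|\nabla u|^2+|u|^6\big)dx.$$
Let $u_1=P_{\leq1/R}u$ and $u_2=u-u_1$, so that $m(x)\leq2|u_1(x)|^2+2|u_2(x)|^2$. By Young's inequality and \eqref{local.mass}, and then by \eqref{refined} and \eqref{beta.q},
\begin{align*}
\frac1{R^3}\iint_{|x-y|\leq2R}m(x)m(y)&\leq C\|u_1\|_{L^4}^2\|u\|_{L^4}^2+\frac{C}{R^2}\|u_2\|_{L^2}^2(\MMM q)^2\\
&\leq C\Big(\NH{u_1}+\frac1{R^2}\|u_2\|_{L^2}^2\Big)(\MMM q)^2.
\end{align*}
The three quantities
$$\int_{|x|\geq R/8}\big(|\nabla u|^2+|u|^6\big)dx,\qquad \NH{u_1},\qquad \frac1{R^2}\|u_2\|^2_{L^2}$$
keep their values when $u$ is replaced by the element \eqref{center} of $\KKK$ and $R$ by $R/\ell(t)\geq R$. By dominated convergence and the compactness of $\KKK$, they tend to $0$ as $R\to\infty$, uniformly in $t$. Thus \eqref{step3} implies \eqref{lower}.
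\end{proof}

\section{Proof of main results}
\label{sec.proof}

\begin{proof}[Proof of Theorem \ref{th.rigid}]
By Proposition \ref{prop.K} \eqref{K.limit} and the conservation of energy, it suffices to show that $\KKK$ meets $\WWW$. Assume that it does not. Let $u$ now denote the $\AAA$-solution with $\ell\leq1$ on $\RR$ given by Proposition \ref{prop.K} \eqref{K.bounded}, and let $c$ and $L_0$ be given by Proposition \ref{prop.virial}. Increasing $L_0$, we may assume that $\int_{|y|\leq L_0}|f|^2$ has a positive lower bound on $\KKK$.

\step{Step 1: integration of the virial estimate.}
Let $\Lambda>0$, and consider the intervals $I_k$ of Proposition \ref{prop.blocks}. For $t\in[t_k,t_{k+1})$, put $h(t)=h_k$ and $L(t)=L_0h_k$, so that $L_0\ell(t)\leq L(t)\leq L_0$. For $R\geq8AL_0$, let
$$\NNN_R(t):=\int_{|y-x(t)|\leq R/2}\frac{m(t,y)}{L(t)+|y-x(t)|}\,dy.$$
Restricting the integral to $\{|y-x(t)|\leq L_0\ell(t)\}$, we find $c_1>0$, independent of $\Lambda$ and $R$, such that
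\begin{equation}
\label{N.lower}
\NNN_R(t)\geq c_1\frac{\ell(t)^2}{h(t)}.
\end{equation}

Integrate \eqref{lower} with $L=L_0h_k$ on each $I_k\cap[-T,T]$, and sum over $k$. By \eqref{G.bounds}, the boundary terms are at most $CR^3+C_1\sum h_k^3$. The sum runs over the intervals which meet $(-T,T)$, and $C_1$ is independent of $\Lambda$, $R$ and $T$. All these intervals, except at most two, are contained in $[-T,T]$. By \eqref{blocks} and \eqref{N.lower},
$$\sum h_k^3\leq2+\frac1\Lambda\int_{-T}^T\frac{\ell^2}{h}\,dt\leq2+\frac1{c_1\Lambda}\int_{-T}^T\NNN_R\,dt.$$
We fix $\Lambda=2C_1/(cc_1)$. Then, for all $T>0$ and $R\geq8AL_0$,
\begin{equation}
\label{integrated}
\frac c2\int_{-T}^T\NNN_R\,dt\leq CR^3+\frac CR\int_{-T}^T\int_{R/8\leq|y-x(t)|\leq3R}m\,dy\,dt+\eps(R)\int_{-T}^T(\MMM q)^2dt.
\end{equation}

\step{Step 2: choice of the times.}
Let $K(T)=\int_{-T}^T\ell$. Since $\ell\leq1$, we have $K(T)\leq2T$, and $K(T)\to\infty$ by Proposition \ref{prop.blocks}. Choose $T_n\geq n$ such that
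$$\frac{K(T_n)}{T_n}\geq\frac12\sup_{T\geq n}\frac{K(T)}{T}.$$
Then $\|\ell^{1/2}\|_{(T_n)}^2\leq2K(T_n)/T_n$, and \eqref{q.mean} gives
\begin{equation}
\label{good.times}
\int_{-T_n}^{T_n}(\MMM q)^2dt\leq CK(T_n).
\end{equation}
By \eqref{local.mass} and \eqref{good.times}, the numbers
$$\mu_{j,n}:=\frac{2^{-j}}{K(T_n)}\int_{-T_n}^{T_n}\int_{2^j\leq|y-x(t)|<2^{j+1}}m\,dy\,dt$$
are bounded independently of $j$ and $n$. After a diagonal extraction, $\mu_{j,n}\to\mu_j$ for all $j$, and the sequence $(\mu_j)_j$ is bounded.

\step{Step 3: conclusion of the proof.}
Fix $j_0$ with $2^{j_0}\geq L_0$, and take $R=2^J$ with $J$ large. We have two lower bounds for $\NNN_R$. By \eqref{N.lower} and \eqref{blocks}, $\NNN_R\geq c_1\ell/C'_\Lambda$. Moreover,
$$\NNN_R(t)\geq\frac13\sum_{j=j_0}^{J-2}2^{-j}\int_{2^j\leq|y-x(t)|<2^{j+1}}m\,dy.$$
Take $T=T_n$ in \eqref{integrated}, divide by $K(T_n)$ and let $n\to\infty$. The term $CR^3$ disappears. We obtain constants $c_2,C>0$, independent of $J$, such that
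\begin{equation}
\label{final}
c_2+c_2\sum_{j=j_0}^{J-2}\mu_j\leq C\sum_{j=J-3}^{J+1}\mu_j+C\eps(2^J).
\end{equation}
The right-hand side is bounded as $J\to\infty$, so the series $\sum\mu_j$ converges. Then $\mu_j\to0$, and the right-hand side of \eqref{final} tends to $0$. This contradicts $c_2>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.scatter}]
If the theorem were false, Lemma \ref{lem.CP} \eqref{CP.crit} would provide a nonzero solution satisfying the assumptions of Theorem \ref{th.rigid}, with $E(u_0)<E(W)$. By that theorem, there is no such solution.
\end{proof}

\section{Appendix}

\subsection{Two classical inequalities}
\label{app.classical}
The first inequality in \eqref{refined} is a refined Sobolev inequality in the sense of \cite{GeMeOr97}. We have $|P_\kappa f|\leq C\kappa^{-1}\MMM(|\nabla f|)$. Summing over dyadic frequencies, we get, for all $\kappa>0$,
$$|f|\leq\kappa\beta(f)+C\kappa^{-1}\MMM(|\nabla f|).$$
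Optimizing in $\kappa$ gives $|f|^2\leq C\beta(f)\MMM(|\nabla f|)$, and we take $L^2$ norms. The second inequality follows from $\|f\|_{L^5}^5\leq\|f\|_{L^4}^2\|f\|_{L^6}^3$.

To prove \eqref{maximal}, let $T'\geq T$, and write $g=g_1+g_2$ with $g_1=g\one_{[-2T',2T']}$. Then $\int(\MMM g_1)^2\leq C\int g_1^2\leq CT'\|g\|_{(T)}^2$. If $|t|\leq T'$, the interval $[t-r,t+r]$ meets the support of $g_2$ only if $r\geq T'$, and it is then contained in $[-2r,2r]$. By the Cauchy--Schwarz inequality, $\MMM g_2\leq C\|g\|_{(T)}$ on $[-T',T']$.\qed

\subsection{Proof of Lemma \ref{lem.weight}}
\label{app.weight}
Let
$$\phi_0(r)=\frac{r}{\sqrt{1+r^2}},\qquad \phi(r)=1-\chi(r/A)\big(1-\phi_0(r)\big).$$
Then $\phi_0\leq\phi\leq1$, $\phi'\geq0$, $\phi=\phi_0$ on $[0,A]$ and $\phi=1$ on $[2A,\infty)$. The $k$-th derivative of $1-\phi_0$ is $O(r^{-2-k})$ at infinity. This gives \eqref{X.bounds}, uniformly in $A\geq4$.

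\step{Proof of \eqref{bilaplacian}.}
For $|z|\leq A$,
$$-\Delta\dv X=-\Delta^2\sqrt{1+|z|^2}=15(1+|z|^2)^{-7/2},$$
which is larger than $1$ if $|z|\leq1$. Since $\Delta\dv\hat z=0$ outside the origin, $\Delta\dv X$ vanishes for $|z|\geq2A$, and it is $O(A^{-5})$ for $A\leq|z|\leq2A$. Hence the left-hand side of \eqref{bilaplacian} is at least
$$Q-\frac{C}{A^2}\int m\,\MMM_Lm,\qquad Q:=\frac1{L^3}\iint_{|x-y|\leq L}m(x)m(y).$$
It remains to show $\int m\MMM_Lm\leq CQ$ with $C$ absolute, and to fix $A$ large.

Let $\tilde m=L^{-3}\,m*\one_{\{|z|\leq L/2\}}$, so that $\|\tilde m\|_{L^2}^2\leq CQ$. If $r\geq L$ and $|y-y'|\leq L/2$, then $\int_{|x-y|\leq r}m\leq C\int_{|x-y'|\leq2r}\tilde m$. Thus $\MMM_Lm(y)\leq C\MMM\tilde m(y')$. Averaging in $y'$ and integrating against $m(y)\,dy$, we get
$$\int m\,\MMM_Lm\leq C\int\tilde m\,\MMM\tilde m\leq C\|\tilde m\|_{L^2}^2\leq CQ.$$

\step{Proof of \eqref{weighted}.}
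We may assume $y=0$. Let $r_j=2^{-j-1}R$ for $0\leq j\leq N$, where $N$ is such that $L\leq r_N<2L$. For $j<N$, let
$$\Omega_j=\{r_j/2\leq|x|\leq r_j\},\qquad \widetilde\Omega_j=\{r_j/4\leq|x|\leq2r_j\},$$
and let $\Omega_N=\{|x|\leq r_N\}$, $\widetilde\Omega_N=\{|x|\leq2r_N\}$. The sets $\Omega_j$ cover $\{|x|\leq R/2\}$. The sets $\widetilde\Omega_j$ are contained in $\{|x|\leq R\}$ and have bounded overlap. By Hardy's inequality,
$$n_j:=\int_{\widetilde\Omega_j}\big(|\nabla g|^2+r_j^{-2}g^2\big)\quad\text{satisfies}\quad\sum_jn_j\leq C\NH g^2.$$
Let $D_jg$ be the angular gradient $(\Id-\hat x\otimes\hat x)\nabla g$ if $j<N$, and $D_Ng=\nabla g$. We claim
\begin{equation}
\label{shell}
\int_{\Omega_j}g^6\leq Cn_j^2\int_{\widetilde\Omega_j}\big(|D_jg|^2+r_j^{-2}g^2\big).
\end{equation}
By scaling we can take $r_j=1$. For $j=N$, this is Sobolev's inequality. For $j<N$, use a finite partition of unity on $\Omega_j$, supported in $\widetilde\Omega_j$ and subordinate to charts of polar coordinates $(r,\vartheta_1,\vartheta_2)$. Apply \eqref{aniso} to each piece in these coordinates. The factor corresponding to $\vartheta_1$ is bounded by the integral on the right of \eqref{shell}, up to a constant, and each of the other two by $Cn_j$.

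On $\widetilde\Omega_j$ we have $r_j^{-1}|D_jg|^2\leq C\,\nabla X_L:\nabla g\otimes\nabla g$ by \eqref{DX}. For $j=N$, this uses that $\phi'=\phi_0'$ is bounded from below on $[0,4]$. Also, $r_j^{-3}\int_{\widetilde\Omega_j}g^2\leq8\MMM_L(g^2)(0)$. Dividing \eqref{shell} by $r_j$ and summing over $j$, we obtain \eqref{weighted}, since $\sum_jn_j^2\leq C\NH g^4$.\qed

\subsection{Proof of the virial identity}
\label{app.virial}
Solutions of \eqref{CP} satisfy, in the sense of distributions, the local conservation laws
$$\partial_tm=-2\dv p,\qquad \partial_tp=-2\dv\re(\nabla\overline u\otimes\nabla u)+\frac23\nabla|u|^6+\frac12\nabla\Delta m.$$
As functions of time, $m$ is continuous in $L^3$, $p$ and $\nabla m$ are continuous in $L^{3/2}$, and $\nabla\overline u\otimes\nabla u$ and $|u|^6$ are continuous in $L^1$. Since $Y\in C_0^\infty$, the first law shows that $Y*m$ is of class $C^1$ with values in the Sobolev space $W^{3,3}\subset W^{1,\infty}$. The second law shows that $p$ is of class $C^1$ with values in the dual of $W^{3,3}$. We can thus differentiate $G_{L,R}=\int(Y*m)\cdot p$ by the product rule. Integration by parts gives \eqref{virial}. In the last term it is licit because $m(t)\in L^2$, by Proposition \ref{prop.decay}.\qed

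\end{document}
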